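\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{hyp}[definition]{Hypothesis}
\newtheorem{remark}[definition]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
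\newcommand{\bA}{\mathbf A}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ff}{\mathfrak f}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\tf}{\mathrm{tf}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dR}{D_{\mathrm{dR}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}

\title[Tate--Shafarevich groups over $\Zp^d$-extensions]{An Iwasawa formula for Tate--Shafarevich groups of abelian varieties over $\Zp^d$-extensions of number fields}
\author{Claude}
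\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime that splits completely in a number field $K$, let $A/K$ be an abelian variety with arbitrary reduction, and let $K_n$ be the $n$-th layer of any $\Zp^d$-extension of $K$. Write $r_n$ for the Selmer corank of $A$ over $K_n$, and $p^{e_n}$ for the order of the $p$-primary Tate--Shafarevich group modulo its divisible part. We prove that $e_n$ agrees, up to $O(r_n)$, with a polynomial in $p^n$ and $n$ whose coefficients are rational and periodic in $n$. If $r_n$ is bounded, there is no error term for large $n$. This extends the growth formula of I\c{s}{\i}k and Lei for supersingular abelian varieties of $\mathrm{GL}_2$-type over $\Zp$-extensions. The main tool is a generalization of Monsky's theorem on $p$-adic power series to functions built from overconvergent $(\varphi,\Gamma)$-modules.
\end{abstract}

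\maketitle

\section{Introduction}

Let $K_\infty/K$ be a $\Zp^d$-extension of a number field, and let $h_n$ be the class number of its $n$-th layer $K_n$. When $d=1$, Iwasawa's formula reads $\ord_p(h_n)=\mu p^n+\lambda n+\nu$ for $n\gg0$. For general $d$, Cuoco and Monsky \cite{CM81} obtained
\[
\ord_p(h_n)=\mu p^{dn}+\lambda np^{(d-1)n}+O(p^{(d-1)n}).
\]
Greenberg asked whether the right-hand side can be replaced by a polynomial in $p^n$ and $n$ (see \cite[\S7]{CM81}). Exact formulas of this kind have been proved for function fields by Wan \cite{Wan19}, and for graphs (see \cite{Kat26} and its references), using a theorem of Monsky \cite{Mon81} on the values of a power series at roots of unity.

Mazur \cite{Maz72} carried Iwasawa's formula over to Tate--Shafarevich groups of abelian varieties with good ordinary reduction. At a supersingular prime his control theorem fails, and the coefficients may depend on the parity of $n$. For elliptic curves over cyclotomic $\Zp$-extensions, this was worked out by Kurihara \cite{Kur02}, Kobayashi \cite{Kob03}, Perrin-Riou \cite{PR03}, Pollack \cite{Pol05}, Sprung \cite{Spr13} and Lei--Lim \cite{LL22}. Forr\'as and Lei \cite{FL26} recently treated certain CM curves with additive reduction. Over imaginary quadratic fields, there are results for anticyclotomic towers \cite{LLM23,IL24}, and for split prime towers by Kundu and M\"uller \cite{KM26}.

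Iovita and Pollack \cite{IP06} allowed any $\Zp$-extension of a number field in which $p$ splits completely, provided that the primes above $p$ are totally ramified. In this setting, I\c{s}{\i}k and Lei \cite[Theorem A]{IL25} gave a growth formula for abelian varieties of $\mathrm{GL}_2$-type over $\mathbb Q$ with good supersingular reduction. They assume that all signed Selmer groups are cotorsion and that the Tate--Shafarevich groups are finite.

For $\Zp^2$-extensions at supersingular primes, Mordell--Weil ranks were bounded by Lei--Sprung \cite{LS20} and Dion--Ray \cite{DR}. We know of no formula in the literature for Tate--Shafarevich groups at non-ordinary primes when $d\ge2$. In this article we prove one for every $d$, every abelian variety and every type of reduction.

\subsection{Statement of the main theorem}
Let $p$ be an odd prime, $K$ a number field, and $K_\infty/K$ a Galois extension with group $\Gamma\cong\Zp^d$, $d\geq1$. Let $K_n$ be the fixed field of $\Gamma^{p^n}$, and put $G_n=\Gal(K_n/K)$ and $\Lambda=\Zp[[\Gamma]]$. Let $A/K$ be an abelian variety with an action of the ring of integers $\cO_F$ of a number field $F$, and let $v\mid p$ be a prime of $F$. The choice $F=\mathbb Q$, $v=p$ is always allowed.

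\begin{hyp}\label{hyp}
For every prime $\fp\mid p$ of $K$, either $K_\fp=\Qp$ or $A$ has good ordinary reduction at $\fp$.
\end{hyp}

If $p$ splits completely in $K$, this imposes no condition on $A$ or $K_\infty$. Put
\[
r_n=\operatorname{corank}_{\Zp}\Sel_{v^\infty}(A/K_n),\qquad
p^{e_n}=\#\bigl(\Sha(A/K_n)[v^\infty]/\mathrm{div}\bigr),
\]
where $\mathrm{div}$ is the maximal divisible subgroup. We call $(a_n)$ an \emph{Iwasawa sequence} if there are periodic functions $\mu_i,\lambda_i:\mathbb Z\to\mathbb Q$ such that
\[
a_n=\sum_{i=0}^{d}\mu_i(n)\,p^{in}+n\sum_{i=0}^{d-1}\lambda_i(n)\,p^{in}\qquad\text{for }n\gg0 .
\]

\begin{thmx}\label{main}
Under Hypothesis \ref{hyp}, we have:
\begin{itemize}
\item[(i)] $(r_n)$ is an Iwasawa sequence with all $\lambda_i=0$.
\item[(ii)] There is an Iwasawa sequence $(a_n)$ such that $e_n=a_n+O(r_n)$.
\item[(iii)] If $r_n$ is bounded, then $(e_n)$ is an Iwasawa sequence.
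\end{itemize}
\end{thmx}

In particular, $e_n=O(p^{dn})$. As soon as $r_n=o(p^{dn})$, parts (i) and (ii) give the analogue of the Cuoco--Monsky formula,
\[
e_n=\mu(n)\,p^{dn}+\lambda(n)\,np^{(d-1)n}+O(p^{(d-1)n}).
\]
Part (iii) is an exact formula of the kind Greenberg asked for. Periodic coefficients are needed already for $d=1$, by \cite{Kur02}.

\begin{remark}
It is shown in \cite[\S7]{IL25} that the hypotheses made there force $r_n$ to be bounded. Their setting therefore falls under the case $d=1$ of part (iii). We remove the assumptions on the rank of $\Gamma$, on ramification in $K_\infty$, on the field of definition, endomorphisms and reduction of $A$, and on the finiteness of $\Sha$. Part (ii) needs no cotorsion hypothesis of any kind. On the other hand, \cite{IL25} expresses the coefficients through signed Iwasawa invariants, and we do not recover that description.
\end{remark}

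\begin{remark}
Since any reduction is allowed, we may apply the theorem to a Weil restriction. Suppose that $p$ splits completely in $K$ and that $K'/K$ is a finite extension linearly disjoint from $K_\infty$. Then the conclusions hold for every abelian variety over $K'$ and the tower $K'K_\infty/K'$, however $p$ ramifies in $K'$.
\end{remark}

\begin{remark}
We work one character of $\Gamma$ at a time. The main new ingredient is Theorem \ref{thm:val}, which extends Monsky's theorem to the functions that describe non-ordinary local conditions. Our constructible sets are Monsky's semi-algebraic sets with congruence conditions added. The operators $g_*$ in \S\ref{sec:exp} are modelled on Colmez's direct images under local diffeomorphisms \cite{Col10}. For related interpolation of dual exponential maps at highly ramified characters, see Rodrigues Jacinto \cite{RJ18}. The passage from characters to $K_n$ follows the Cassels--Tate proof of the isogeny invariance of the Birch--Swinnerton-Dyer conjecture \cite[I.7]{Mil06}.
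\end{remark}

\subsection{Organization}
Section \ref{sec:con} introduces constructible functions of a character and computes their sums. Section \ref{sec:per} shows that valuations of period functions are constructible. In Section \ref{sec:exp} we express dual exponential maps by period functions, and in Section \ref{sec:sel} we apply this to Selmer groups of twists. Theorem \ref{main} is proved in Section \ref{sec:proof}. Appendix \ref{app} contains a computation of local volumes.

\subsection{Outlook}
One would like an exact formula with no hypothesis at all, and Theorem \ref{main} falls short of this in two ways. At a non-ordinary prime with $K_\fp\neq\Qp$, the local tower need not be cyclotomic, and Section \ref{sec:exp} does not apply. When $r_n$ is unbounded, we only estimate the two lattice indices in \eqref{eq:key}. They are the sole source of the error term in (ii).

\section{Constructible functions on the character group}\label{sec:con}

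Let $C=\mathbb C_p$, with ring of integers $\cO$ and $\ord(p)=1$. Fix compatible primitive $p^m$-th roots of unity $\zeta_m$. For $\xi\in\mu_{p^\infty}$, let $p^{o(\xi)}$ be its order. Let $\hG=\bigcup_n\widehat G_n$ be the group of finite order characters of $\Gamma$.

\begin{definition}
A subset of $\hG$ is \emph{constructible} if it is a finite Boolean combination of sets defined by conditions of the following types, where $\gamma,\gamma'\in\Gamma$:
\begin{itemize}
\item[(C1)] $\chi(\gamma)=\xi$;
\item[(C2)] $o(\chi(\gamma))\le o(\chi(\gamma'))+k$, with $k\in\mathbb Z$;
\item[(C3)] $\chi(\gamma)\in\{\zeta_m^a: m\ge N,\ m\equiv m_0\bmod N,\ a\equiv a_0\bmod p^N\}$, with $p\nmid a_0$.
\end{itemize}
A function $\hG\to\mathbb Q$ is \emph{constructible} if, on each piece of a finite constructible partition, it is a $\mathbb Q$-linear combination of functions $p^{-o(\chi(\gamma))}$. Constants are obtained from $\gamma=1$.
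\end{definition}

Constructible functions are bounded. A \emph{coset of dimension $d'$} is a set $\chi_0\widehat{\Gamma'}$, where $\Gamma'\cong\Zp^{d'}$ is a quotient of $\Gamma$. Multiplying $\xi$ by a fixed root of unity affects $o(\xi)$ and (C3) for only finitely many $\xi$. Hence constructibility on a coset has the same meaning in $\hG$ as in $\widehat{\Gamma'}$. A set is \emph{thin} if it lies in a finite union of cosets of dimension $<d$. For example, $\{o(\chi(\gamma))\le k\}$ is thin if $\gamma\ne1$.

\begin{lemma}\label{lem:sum}
(i) If $f$ is constructible, then $\Sigma_n=\sum_{\chi\in\widehat G_n}f(\chi)$ is an Iwasawa sequence. All its $\lambda_i$ vanish if $f$ is the indicator function $1_Z$ of a constructible set.

(ii) Let $Z\ne\emptyset$ be constructible, and let $d'$ be minimal such that $Z$ lies in a finite union of cosets of dimension $d'$. Then $\#(Z\cap\widehat G_n)\asymp p^{d'n}$.
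\end{lemma}

\begin{proof}
Let $\gamma_j$ be the non-trivial elements occurring in the definition of $Z$. Put $q=p^N$, where $N$ is a common multiple of the moduli in (C3). For some $k$,
\begin{equation}\label{eq:hom}
\chi\in Z\iff\chi^q\in Z\qquad\text{whenever all }o(\chi(\gamma_j))>k .
\end{equation}

(i) We use induction on $d$, the case $d=0$ being trivial. We may assume that $f=1_Z\,p^{-\kappa o(\chi(\gamma))}$ with $\gamma\ne1$ and $\kappa\in\{0,1\}$. By \eqref{eq:hom}, the constructible function $f(\chi^q)-q^\kappa f(\chi)$ has thin support. It is thus a sum of constructible functions on cosets of dimension $d-1$. Summing over $\widehat G_{n+N}$ gives
\[
\Sigma_{n+N}=q^{d-\kappa}\Sigma_n+b_n,
\]
where $(b_n)$ is an Iwasawa sequence for $d-1$, whose $\lambda_i$ vanish if $\kappa=0$. Solve this recurrence on each class modulo $N$. The only resonant term is $p^{(d-1)n}$ when $\kappa=1$, and it produces $np^{(d-1)n}$.

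(ii) After restricting to a coset, we may assume that $Z$ is not thin. It then contains a character with all $o(\chi(\gamma_j))>k$. By \eqref{eq:hom}, it contains all $q^i$-th roots of this character, and there are $q^{di}$ of them.
\end{proof}

Let $\fu$ be an ultrafilter of the Boolean algebra of constructible sets. A statement holds \emph{eventually} if it holds on some member of $\fu$, and limits along $\fu$ are defined accordingly. The space of ultrafilters is compact. Therefore a function is constructible if, for every $\fu$, it eventually agrees with a constructible function; the same holds for sets. We call $\fu$ \emph{generic} if it contains no thin set.

\begin{lemma}\label{lem:ultra}
(i) If $f$ is constructible, so is the set $\{f\ge0\}$.

(ii) If $\fu$ is generic, there is a basis $\tau_1,\dots,\tau_d$ of $\Gamma$ such that the integers $m_i=o(\chi(\tau_i))$ satisfy $m_i-m_{i+1}\to\infty$ and $m_d\to\infty$ along $\fu$.
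\end{lemma}

\begin{proof}
(i) Along any $\fu$, each difference $o(\chi(\gamma))-o(\chi(\gamma'))$ is eventually constant or tends to $\pm\infty$. Group the terms of $f$ whose differences are constant. The largest non-zero group determines the sign eventually.

(ii) Order a basis so that $m_1$ is eventually maximal. For each $i>1$ and each $k$, there is a unique class $b_i$ modulo $p^k$ such that $o(\chi(\tau_i\tau_1^{-b_i}))\le m_1-k$ eventually. These classes define $b_i\in\Zp$. Replace $\tau_i$ by $\tau_i\tau_1^{-b_i}$, and repeat with $\tau_2,\dots,\tau_d$.
\end{proof}

\section{Valuations of period functions}\label{sec:per}

\subsection{Period functions}
Put $\cG=\Gal(\overline{\mathbb Q}_p/\Qp)$. Let $C^\flat$ be the tilt of $C$, with $\ord(x)=\ord(x^\sharp)$, and let $\theta$ be Fontaine's map, so that $\theta[x]=x^\sharp$. Put $\epsilon=(\zeta_m)_m$, $\pi=[\epsilon]-1$ and $t=\log(1+\pi)$. Let $\bA\subset W(C^\flat)$ be Fontaine's Cohen ring of $\mathbb F_p((\pi))^{\rm sep}$. Let $\bA^\dagger$ be its subring of elements $\sum p^k[x_k]$ with $\ord x_k\ge-c(k+1)$ for some $c$. The ring $R_c=\Zp[[\pi,p/\pi^c]]$ consists of the analytic functions over $\Qp$ bounded by $1$ on the annulus $0<\ord\pi<1/c$.

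Let $T$ be a lattice in a $p$-adic representation $V$ of $\cG$. By \cite{CC98}, the $(\varphi,\Gamma)$-module $D(T)$ has a basis $(\be_i)$ in $T\otimes\bA^\dagger$ that spans an \'etale $(\varphi,\Gamma)$-module over $\bigcup_cR_c[1/\pi]$. Inverting $p$ gives $D^\dagger(V)$. A subset of $D^\dagger(V)$ is \emph{bounded} if its coordinates lie in a single $p^{-k}R_c$. The operators $\varphi$, $\psi$ and $\sigma_a$, for $a\in\Zp^\times$, send bounded sets to bounded sets.

Suppose that $V$ is de Rham with $\Fil^1\dR(V)=0$. For $z\in D^\dagger(V)$ and $m\gg0$, the element $\varphi^{-m}(z)$ lies in $\Fil^0(\Qp(\zeta_m)((t))\otimes\dR(V))$; see \cite[\S5]{Ber02}. Denote its constant term by
\[
z(\zeta_m)\in\Qp(\zeta_m)\otimes\Fil^0\dR(V),
\]
and define $z(\xi)$ for $o(\xi)=m$ by Galois conjugation. Thus $z(\zeta_m)=(h\otimes\theta\varphi^{-m})(z)$, where $h:V\to C\otimes\Fil^0\dR(V)$ is the equivariant Hodge--Tate projection. For $z$ in a bounded set and $o(\xi)\gg0$, these values are defined and uniformly bounded, and
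\begin{equation}\label{eq:rules}
\begin{gathered}
(fz)(\xi)=f(\xi-1)z(\xi),\qquad(\sigma_az)(\xi)=z(\xi^a),\\
(\varphi z)(\xi)=z(\xi^p),\qquad(\psi z)(\xi)=p^{-1}\textstyle\sum_{\rho^p=\xi}z(\rho).
\end{gathered}
\end{equation}
We call $V$ \emph{extremal} if moreover $\Fil^0\dR(V)$ is a line, which we then identify with $\Qp$. Tensor products of extremal representations are extremal.

\begin{definition}
Let $W$ be extremal and $\gamma\in\Gamma$. A \emph{period function of type $(W,\gamma)$} is a function $s:\hG\to C$ with the following properties.
\begin{itemize}
\item[(a)] On each set $\{\chi(\gamma)=\xi\}$, it agrees with an element of $\Lambda\otimes\overline{\mathbb Q}_p$.
\item[(b)] For $o(\chi(\gamma))\gg0$ we have $s(\chi)=\sum_iz_i(\chi(\gamma))\lambda_i(\chi)$, where $(z_i)$ is bounded in $D^\dagger(W)$ and $\lambda_i\to0$ in $\cO_E[[\Gamma]]$ for some finite $E/\Qp$.
\end{itemize}
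A \emph{form of type} $(W_j,\gamma_j)_{1\le j\le s}$ is a finite sum of products $\prod_js_j$, where $s_j$ is a period function of type $(W_j,\gamma_j)$.
\end{definition}

Period functions restrict to period functions on cosets. Indeed, if $\rho^{p^m}=1$, write $z=\sum_{0\le a<p^m}(1+\pi)^a\varphi^m(z_a)$. Then $z(\rho\xi)=\sum_a\rho^a\cdot((1+\pi)^a\varphi^mz_a)(\xi)$.

\begin{theorem}\label{thm:val}
Let $\Phi$ be a form. Its zero set is constructible, and on the complement $\ord\Phi(\chi)$ agrees with a constructible function.
\end{theorem}

\begin{proof}
By induction on $d$ and compactness, it suffices to work along a generic ultrafilter $\fu$. Choose $\tau_i$ and $m_i$ as in Lemma \ref{lem:ultra}.

By \eqref{eq:rules}, a function of type $(W,\gamma^b)$ with $b\ne0$ is also of type $(W,\gamma)$. A product of functions of types $(W,\gamma)$ and $(W',\gamma)$ has type $(W\otimes W',\gamma)$. A function of type $(W,1)$ lies in $\Lambda\otimes\overline{\mathbb Q}_p$, so it has type $(\Qp,\gamma)$ for any $\gamma$. We may therefore assume that the $\gamma_j$ lie outside $\Gamma^p$ and generate distinct closed subgroups.

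\smallskip
\emph{Step 1: a period ring and its specializations.} Let $E$ contain all the coefficients. Let $\breve E$ be the completion of its maximal unramified extension, with integers $\breve\cO$, uniformizer $\varpi$ and residue field $\bar k$. Let $\cB_0$ be the $p$-adic completion of $\breve\cO[[\Gamma]][1/\prod_j(\gamma_j-1)]$. Put $\cH=\Gal(\overline{\mathbb Q}_p/\Qp^{\rm ab})$, so that $\bA^\cH$ is the $p$-adic completion of $W(\bar k)\otimes\Zp[[\pi]][1/\pi]$. Define
\[
\cB=\bigl(\cB_0\otimes_{\bA^\cH}\bA\otimes\cdots\otimes_{\bA^\cH}\bA\bigr)^\wedge_p ,
\]
where the $j$-th of the $s$ copies of $\bA$ is attached to $\cB_0$ by $\pi\mapsto\gamma_j-1$. This ring is flat over $\breve\cO$, and $\cH^s$ acts on it $\cB_0$-linearly.

An element $w$ of the Weil group of $\Qp$ acts on $\bar k$ as $\varphi^{\deg w}$. Let it act $W(\bar k)$-linearly on $W(C^\flat)$ by $w*x=w\varphi^{-\deg w}(x)$. Then $w*\epsilon=\epsilon^{\langle w\rangle}$, where $\langle w\rangle=\chi_{\rm cyc}(w)p^{-\deg w}$. The map $\langle\cdot\rangle$ identifies $\cG/\cH$ with the profinite completion of $\Qp^\times$. Choose a continuous set-theoretic section $\mathsf w:\cG/\cH\to\cG$.

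Write $\chi(\tau_i)=\zeta_{m_i}^{a_i}$ with $a_i\in\Zp^\times$. Define a linear map $\ell_\chi:\Gamma\to\Qp$ by $\ell_\chi(\tau_i)=a_ip^{-m_i}$, so that $\chi(\gamma)=(\epsilon^{\ell_\chi(\gamma)})^\sharp$. Because of (C3), each $\ell_\chi(\tau_i)$ converges in $\cG/\cH$ along $\fu$. Let $\tau_{i(j)}$ be the first basis element occurring in $\gamma_j$, and let $b_j\neq0$ be its exponent. Then $\ell_\chi(\gamma_j)/\ell_\chi(\tau_{i(j)})\to b_j$. Put
\[
w_j=\mathsf w(\ell_\chi(\gamma_j)),\qquad w_i'=\mathsf w(\ell_\chi(\tau_i)),\qquad g_j=(w'_{i(j)})^{-1}w_j .
\]
These converge in $\cG$; write $w_j^\infty$ and $g_j^\infty$ for the limits of $w_j$ and $g_j$. The degree of $g_j$ is eventually constant, and $\langle g_j^\infty\rangle=b_j$. We obtain ring homomorphisms
\[
\iota_\chi:\cB\to\breve\cO\otimes_{W(\bar k)}W(C^\flat),
\]
given by $\gamma\mapsto[\epsilon^{\ell_\chi(\gamma)}]$ on $\Gamma$ and by $x\mapsto w_j*x$ on the $j$-th copy of $\bA$.

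\smallskip
\emph{Step 2: if $0\ne\bar\beta\in\cB/\varpi$, then eventually $\ord\iota_\chi(\bar\beta)=\sum_ic_ip^{-m_i}$ for some constants $c_i\in\mathbb Q$.} Take a large $\cG$-stable finite extension $k'((y))$ of $\mathbb F_p((\pi))$ inside $\bA/p$. Write $\pi=Q(y)$; then $Q'\ne0$ by separability. After clearing denominators, we may assume that $\bar\beta$ comes from the finite free $\bar k[[\Gamma]]$-algebra $B=\bar k[[\Gamma]][y_1,\dots,y_s]$. Here $y_j$ is a root of the Eisenstein polynomial of $y$, with $\pi$ replaced by $\gamma_j-1$. The primes $(\gamma_j-1)$ of $\bar k[[\Gamma]]$ are distinct. At the $j$-th of them, the $j$-th polynomial is Eisenstein and the others are \'etale. Hence $B$ is a domain.

For a large integer $N$, consider in $\bar k[[Z_1,\dots,Z_d]]$ the elements $Y_1=Z_1$ and $Y_i=Z_iY_{i-1}^N$. Embed $\bar k[[\Gamma]]$ in this ring by $\tau_i\mapsto1+Q(Y_i)$. We have $\ord(w_i'*y)=p^{-m_i}\ord y$. So eventually $Y_i\mapsto w'_i*y$ defines a specialization $\bar k[[Z]]\to\cO_{C^\flat}$. It extends $\iota_\chi$ on $\bar k[[\Gamma]]$, and $\ord Z_{i+1}/\ord Z_i\to\infty$.

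Fix $j$, put $i=i(j)$, and write $g_j^\infty*y=P(y)$. Then
\[
Q(P(Y_i))=\tau_i^{b_j}-1\equiv\gamma_j-1\pmod{Y_i^N}.
\]
Also $Q'(P(Y_i))$ is $Y_i^c$ times a unit, with $c$ independent of $N$. Take $N\ge2c+2$. By Hensel's lemma, the equation $Q(\tilde y_j)=\gamma_j-1$ has a unique solution with $\tilde y_j\equiv P(Y_i)\bmod Y_i^{c+1}$. This holds both in $\bar k[[Z]]$ and, after specialization, in $\cO_{C^\flat}$. The element $\iota_\chi(y_j)=w'_i*(g_j*y)$ solves the specialized equation. It eventually satisfies the congruence, because $g_j*y\to P(y)$. Thus $\iota_\chi|_B$ eventually factors through the fixed map $B\to\bar k[[Z]]$, $y_j\mapsto\tilde y_j$.

This map is injective, since $B$ is a domain that is finite over $\bar k[[\Gamma]]$. So $\bar\beta$ becomes a non-zero power series. Take its monomial with least exponent of $Z_d$, then of $Z_{d-1}$, and so on. This monomial eventually dominates the rest of the series, which proves the claim.

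\smallskip
\emph{Step 3: overconvergent elements.} Put $\delta=p^{-m_d}$, so that $\delta\to0$. Let $\cB^\dagger$ be the set of $\beta\in\cB$ for which there is a constant $c$ such that eventually
\[
\iota_\chi(\beta)=\textstyle\sum_k\varpi^k[x_k],\qquad\ord x_k\ge-c(k+1)\delta\quad\text{for all }k .
\]
It is a subring, and $\cB/\cB^\dagger$ has no $\varpi$-torsion. For $\beta\in\cB^\dagger$, the value $\beta(\chi)=\theta\iota_\chi(\beta)$ is eventually defined and respects sums and products. Moreover,
\begin{equation}\label{eq:approx}
\ord\beta(\chi)\ge-o(1),\qquad\ord\bigl(\beta(\chi)-\iota_\chi(\bar\beta)^\sharp\bigr)\ge\ord\varpi-o(1).
\end{equation}
The ring $\cB^\dagger$ contains each copy of $\bA^\dagger$. It also contains each series $\sum_k\lambda_k\,(p/(\gamma_j-1)^c)^k$ with $\lambda_k\in\breve\cO[[\Gamma]]$, and the value of such a series is computed term by term.

Put $W=\bigotimes_jW_j$, and expand the $z_i$ of (b) in bases of the $D^\dagger(W_j)$. For $z=\sum x\otimes b\in W_j\otimes\bA^\dagger$ in such a basis, equivariance of $h_j$ gives $z(\chi(\gamma_j))=\sum h_j(w_jx)\,\theta(w_j*b)$. We therefore obtain an $\cH^s$-invariant element
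\[
\mathbf z=\textstyle\sum_lx_l\otimes\beta_l\in W_{\breve E}\otimes_{\breve\cO}\cB^\dagger
\]
such that eventually
\begin{equation}\label{eq:Phi}
\Phi(\chi)=\sum_lc_l(w)\beta_l(\chi),\qquad c_l(w)=\Bigl(\bigotimes_jh_j\circ w_j\Bigr)(x_l).
\end{equation}
Replace the $\beta_l$ by a basis of the intersection of their $\breve E$-span with $\cB$. Their reductions are then linearly independent over $\bar k$. The span $\mathcal X$ of the $x_l$ is the smallest subspace with $\mathbf z\in\mathcal X\otimes\cB$, so it is stable under $\cH^s$.

\smallskip
\emph{Step 4: suppose that some $c_l(w^\infty)\ne0$.} Let $c$ be one of these numbers of least valuation. Choose $\kappa_l\in\breve\cO$ with the same residue as $c_l(w^\infty)/c$, and put $\beta=\sum\kappa_l\beta_l$. Then $\bar\beta\ne0$. By \eqref{eq:approx} and \eqref{eq:Phi}, the valuation of $\Phi(\chi)/c-\iota_\chi(\bar\beta)^\sharp$ is eventually at least a fixed positive number. By Step 2, $\ord\iota_\chi(\bar\beta)\to0$. Hence eventually $\ord\Phi(\chi)=\ord c+\sum c_ip^{-m_i}$.

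\smallskip
\emph{Step 5: suppose that all $c_l(w^\infty)=0$.} We claim that the $C$-span of $h_j\circ\cH$ contains $h_j\circ g$ for all $g$ in an open subgroup of $\cG$. Let $\mathfrak h\subset\mathfrak g$ be the Lie algebras of the images of $\cH$ and $\cG$ in $\mathrm{GL}(W_j^*)$, tensored with $C$. Then $[\mathfrak g,\mathfrak g]\subset\mathfrak h$. By Sen's theorem \cite{Sen73}, $\mathfrak g$ contains the Hodge--Tate operator $\Theta$. This operator is semisimple, and its kernel is the line $Ch_j$ because $W_j$ is extremal. Thus $\mathfrak g=\mathfrak z+\mathfrak h$, where the centralizer $\mathfrak z$ of $\Theta$ preserves $Ch_j$. The $\mathfrak h$-module generated by $h_j$ is therefore stable under $\mathfrak g$, and hence under an open subgroup of $\cG$. The claim follows.

Since $\mathcal X$ is $\cH^s$-stable and $\cH$ is normal, the functions $c_l$ vanish on $\cH^sw^\infty$. By the claim and multilinearity, they vanish on a neighbourhood of $w^\infty$ in $\cG^s$. So $\Phi(\chi)=0$ eventually, by \eqref{eq:Phi}.
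\end{proof}

\subsection{Linear algebra with period functions}
A function on $\hG$ is \emph{admissible} if, on each piece of a finite constructible partition, it is a quotient of two forms of the same type, with nowhere vanishing denominator. Admissible functions form a ring $\cQ\supset\Lambda$, and they restrict to admissible functions on cosets. Let $\cQ^+$ be the subring of $\cO$-valued ones. We normalize lengths of finitely presented torsion $\cO$-modules by $\len(\cO/a)=\ord a$.

\begin{lemma}\label{lem:smith}
Every matrix over $\cQ$ can be diagonalized by multiplying it on both sides by matrices that are invertible over $\cQ^+$. Consequently, consider a family of $\cO$-modules indexed by $\hG$, obtained from admissible matrices by finitely many kernels, images and cokernels. Its rank is constant on the pieces of a constructible partition, and the length of its torsion is a constructible function.
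\end{lemma}

\begin{proof}
By Theorem \ref{thm:val} and Lemma \ref{lem:ultra}(i), we can partition $\hG$ so that, on each piece, either the matrix vanishes or a fixed entry is non-zero and of least valuation. Clear its row and column, and repeat. The diagonal form shows that kernels over $\cQ^+$ are direct summands and commute with evaluation at $\chi$. The family is thus given by an admissible presentation matrix, and we apply Theorem \ref{thm:val} to its diagonal entries.
\end{proof}

Put $\cR=\cO[G_n]$, and regard it as a subring of $\cM=\prod_{\chi\in\widehat G_n}\cO$. It is self-dual for the pairing $p^{-dn}\sum_\chi x_\chi y_\chi$. Hence $p^{dn}\cM\subset\cR$ and $\len(\cM/\cR)=\frac{dn}2p^{dn}$.

\begin{prop}\label{prop:index}
Let $N_\chi\subset\cO^a$ be the kernel at $\chi$ of an admissible matrix, and put $N=\prod_{\chi\in\widehat G_n}N_\chi$. Then
\[
\len\bigl(N/(N\cap\cR^a)\bigr)=\tfrac{dn}2\rank N+O(p^{dn}).
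\]
\end{prop}

\begin{proof}
Call a function $f$ \emph{tame} if for each $n$ there is a nowhere vanishing $\Delta\in\cR$ with $\Delta f\in\cR$ and $\sum_{\chi\in\widehat G_n}\ord\Delta(\chi)=O(p^{dn})$. Tame functions form a ring containing $C$ and $\Lambda$. We first show that this ring contains $\cQ$.

For $\gamma\ne1$, let $\varepsilon_m$ be the indicator function of $\{o(\chi(\gamma))=m\}$. Its support in $\widehat G_n$ has $O(p^{dn-(n-m)})$ elements, and $p^{n-m+1}\varepsilon_m\in\cR$. Put $\Delta_\gamma=\sum_{m\le n}p^{n-m+1}\varepsilon_m$. Using $p^k\Delta_\gamma$, we see that $f$ is tame if it agrees on each of these supports with an element of $p^{-k}\cR$, for a fixed $k$.

This applies to the indicator functions of (C1) and (C3). It also applies to period functions, because $z_i(\zeta_m)\in p^{-k}\Zp[\zeta_m]$. For (C2), use $\Delta_\gamma\Delta_{\gamma'}$. Finally, if $f$ is tame, nowhere zero and of bounded valuation, then $\Delta f$ serves as a denominator for $1/f$. By Theorem \ref{thm:val}, this applies to $1_Z\Phi+1-1_Z$ whenever the form $\Phi$ has no zero on the constructible set $Z$. So all admissible functions are tame.

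By Lemma \ref{lem:smith}, some $U\in\mathrm{GL}_a(\cQ^+)$ carries $N$ to a sum of modules $1_Z\cM$ with $Z$ constructible. By tameness, $\Delta\cR^a\subset U\cR^a\subset\Delta^{-1}\cR^a$ for some $\Delta$ as above. At the cost of $O(p^{dn})$, we may thus assume that $N=1_Z\cM$. The lattices $\cR\cap N$ and $1_Z\cR$ are dual, so their colengths in $N$ add up to $dn\rank N$. These colengths differ by $O(p^{dn})$, because $1_Z$ is tame.
\end{proof}

\section{Dual exponential maps as period functions}\label{sec:exp}

In this section, $T$ is a lattice in a de Rham representation $V$ of $\cG$ with $\Fil^{-1}\dR(V)=\dR(V)$ and $\Fil^1\dR(V)=0$.

\begin{lemma}\label{lem:M}
There is a bounded, $p$-adically complete $\Zp[[\pi]]$-submodule $M$ of $D^\dagger(V)$ that is stable under $\psi$ and contains every $x\in D(T)$ fixed by a power of $\psi$.
\end{lemma}

\begin{proof}
Choose $b\ge1$ and $c\ge p$ such that the matrix of $\varphi$ and its inverse have entries in $\pi^{-b}R_c$. Put $M_l=\bigoplus_i\pi^{-l}R_c\be_i$. We have $\psi(R_c)\subset R_c$ and $\varphi(\pi)/\pi^p\in R_c^\times$. Hence $\psi(M_l)\subset M_{\lceil(l+b)/p\rceil}$. So $\psi$ preserves $M=M_b$, and it maps $M_l$ into $M_{l-1}$ for $l>b$. It follows that $x\in M+p^kD(T)$ for every $k$. As $M$ is compact in the weak topology, $x\in M$.
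\end{proof}

For a character $\eta$ of $\Zp^\times$ of conductor $p^n$, let $G(\eta)=\sum_c\eta(c)\zeta_n^c$ be its Gauss sum. Its valuation is $n/2$.

\begin{prop}\label{prop:gauss}
There are an integer $n_0$ and a map $M\to D^\dagger(V)$, $x\mapsto x^\natural$, with bounded image, such that
\[
\sum_{c\in(\mathbb Z/p^n)^\times}\eta(c)\,x(\zeta_n^c)=G(\eta)\,x^\natural\bigl(\eta(\exp(-p))\bigr)
\]
for all $\eta$ of $p$-power order and of conductor $p^n$ with $n\ge n_0$.
\end{prop}

\begin{proof}
For $m\gg0$, let $J_m$ be the annulus $p^{-m}\le\ord\pi\le p^{1-m}$. The zeros of $t$ on it are the $\xi-1$ with $o(\xi)=m$. Put $J'_m=J_m\cap J_{m+1}$. For each of these annuli $J$, give $D(J)=\bigoplus_i\cO(J)\be_i$ the supremum norm. The map $\varphi:D(J_m)\to D(J_{m+1})$ has norm at most $p^{b/p^m}$. Fix a large $r$. The maps $\varphi^m:D(J_r)\to D(J_{r+m})$ are then uniformly bounded.

We use Berger's differential module \cite[\S5]{Ber02},
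\[
\mathbf N=\{z\in t^{-1}D(J_r):\varphi^{-r}(z)\in\Qp(\zeta_r)[[t]]\otimes\dR(V)\}.
\]
It satisfies $t\mathbf N\subset D(J_r)\subset\mathbf N$. It is stable under the connection $\partial=t^{-1}\nabla$, where $\nabla$ is the derivative of the action of the $\sigma_a$. We have $\partial\circ(1+\pi)^a\varphi=(1+\pi)^a\varphi\circ(a+p\partial)$.

For an integer $B\ge r$, let $\mathcal P$ be the set of series $g(X)=X+\sum_{i\ge1}c_iX^i$ with $c_i\in p^{iB}\Zp$. It is stable under
\[
g\mapsto g_{a,m}(X)=p^{-m}\bigl(g(a+p^mX)-g(a)\bigr)\qquad(a\in\Zp,\ m\ge0).
\]
Take $B$ large. Then the operators
\[
g_*=\sum_{k\ge0}\frac{t^k}{k!}\,(g(\partial)-\partial)^k\qquad(g\in\mathcal P)
\]
converge and are uniformly bounded on $\mathbf N$, $D(J'_{r-1})$ and $D(J'_r)$. Since $g_*y-y\in t\mathbf N$, the operator $g_*$ preserves $D(J_r)$, and it does not change values at roots of unity. For $0\le a<p$, we have
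\[
g(a+p\partial)-(a+p\partial)=(g(a)-a)+p\,(g_{a,1}(\partial)-\partial),\qquad\varphi(t)=pt .
\]
The binomial theorem therefore gives, for $y\in D(J'_{r-1})$,
\begin{equation}\label{eq:glue}
g_*\bigl((1+\pi)^a\varphi(y)\bigr)=(1+\pi)^{g(a)}\varphi\bigl((g_{a,1})_*y\bigr)\quad\text{in }D(J'_r).
\end{equation}

For $y\in M$, put $y_{a,m}=\psi^m((1+\pi)^{-a}y)\in M$. Consider the sections
\[
\sum_{0\le a<p^m}(1+\pi)^{g(a)}\varphi^m\bigl((g_{a,m})_*y_{a,m}\bigr)\in D(J_{r+m}),\qquad m\ge0 .
\]
They are uniformly bounded. They agree on overlaps, by \eqref{eq:glue} applied to $g_{a,m}$ and to $y_{a,m}=\sum_{0\le a'<p}(1+\pi)^{a'}\varphi(y_{a+p^ma',m+1})$. So they glue to an element $y^g$ of a fixed bounded subset of $D^\dagger(V)$, and
\begin{equation}\label{eq:yg}
y^g(\xi)=\sum_{0\le a<p^m}\xi^{g(a)}\,y_{a,m}(\xi^{p^m})\qquad\text{if }o(\xi)=r+m .
\end{equation}

Put $m_0=2B+1$, and write $n=m_0+m+r$ and $\xi=\eta(\exp(-p))$. Each $x\in M$ is a sum of terms $(1+\pi)^u\varphi^{m_0}(y)$ with $0\le u<p^{m_0}$ and $y\in M$. It suffices to treat one such term. Write $y_{a,m}(\zeta_r)=\sum_iq_{a,i}\zeta_r^i$ with $q_{a,i}\in\Fil^0\dR(V)$. The sum to be computed is
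\[
\sum_{a,i}q_{a,i}\sum_c\eta(c)\,\zeta_n^{c(u+p^{m_0}(a+p^mi))} .
\]
It vanishes if $p\mid u$. Otherwise put
\[
g(X)=up^{-m_0}\log(1+p^{m_0}X/u)\in\mathcal P,\qquad\xi_u=\xi^{p^{m_0-1}/u}.
\]
Then $o(\xi_u)=r+m$ and $\eta(u+p^{m_0}X)^{-1}=\eta(u)^{-1}\xi_u^{g(X)}$. Also $g(a+p^mi)\equiv g(a)+p^mi\bmod p^{r+m}$, since $B\geq r$. By \eqref{eq:yg}, the sum equals $G(\eta)\eta(u)^{-1}y^g(\xi_u)$. So this term contributes $(1+\pi)^{\log(u)/p}\varphi^{m_0-1}\sigma_u^{-1}(y^g)$ to $x^\natural$.
\end{proof}

Now fix a continuous homomorphism $\cG\to\Gamma$. It factors through $U\times\Zp^\times$, where $U$ is the Galois group of the unramified $\Zp$-extension of $\Qp$, generated by $\mathrm{Fr}$. Let $\gamma\in\Gamma$ be the image of $\exp(-p)\in\Zp^\times$. Let $\ff(\chi)$ be the conductor exponent of $\chi|_\cG$. If $\chi|_\cG$ factors through a finite abelian extension $L/\Qp$, the formula $\sum_\sigma\chi(\sigma)\,\sigma\exp^*_L$ defines a map
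\[
\exp^*_\chi:H^1(\Qp,V\otimes\chi)\to C\otimes\Fil^0\dR(V),
\]
which is independent of $L$. Put $\mathbf H=H^1(\Qp,T\otimes\Zp[[U\times\Zp^\times]])$ and $g=\dim\Fil^0\dR(V)$.

\begin{theorem}\label{thm:exp}
There is a function $u:\hG\to C^\times$, with $\ord u(\chi)=-\ff(\chi)/2$, that has the following property. For $x\in\mathbf H$, put $s_x(\chi)=u(\chi)^{-1}\exp_\chi^*(x)$. Then $s_{x_1}\wedge\dots\wedge s_{x_g}$ is a period function of type $(\bigwedge^gV,\gamma)$, for all $x_1,\dots,x_g\in\mathbf H$.
\end{theorem}

\begin{proof}
Let $E_m/\Qp$ be unramified of degree $p^m$. Choose trace-compatible $\nu_m\in\cO_{E_m}$ with $\nu_0=1$; they generate integral normal bases. By Fontaine's isomorphism \cite[Th\'eor\`eme II.1.3]{CC99}, $x$ gives trace-compatible elements
\[
\textstyle\sum_{\sigma\in\Gal(E_m/\Qp)}\sigma(\nu_m)\otimes x_{m,\sigma}\in(\cO_{E_m}\otimes D(T))^{\psi=1}.
\]
The operator $\psi$ permutes the $x_{m,\sigma}$, so they lie in $M$. They form an $M$-valued measure on $U$. Hence there are $y_i\in M$ such that
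\[
\textstyle\sum_\sigma\chi(\sigma)^{-1}x_{m,\sigma}=\sum_{i\ge0}y_i\,(\chi(\mathrm{Fr})-1)^i
\]
for every $\chi$ and all large $m$.

The reciprocity law \cite[Th\'eor\`eme IV.2.1]{CC99} says that, for $n\gg0$, the dual exponential of $x$ over $E_m(\zeta_n)$ is
\[
p^{-n}\textstyle\sum_\sigma\mathrm{Fr}^{-n}\sigma(\nu_m)\,x_{m,\sigma}(\zeta_n).
\]
By \eqref{eq:rules}, this expression is compatible with traces in $n$. So the law holds for all $n\ge n_0$, where $n_0$ depends only on $M$. Let $\eta=\chi|_{\Zp^\times}$ and $n=\max(n_0,\ff(\chi))$. We obtain
\[
\exp^*_\chi(x)=u_0(\chi)\,p^{-n}\sum_i(\chi(\mathrm{Fr})-1)^i\sum_c\eta(c)\,y_i(\zeta_n^c),
\]
where $u_0(\chi)=\chi(\mathrm{Fr})^n\sum_\sigma\chi(\sigma)\sigma(\nu_m)$ is a unit. Put $u(\chi)=u_0(\chi)p^{-\ff(\chi)}G(\eta)$.

The value $\chi(\gamma)$ determines $\eta$, which gives property (a). For $\ff(\chi)\ge n_0$, Proposition \ref{prop:gauss} gives $s_x(\chi)=\sum_iy_i^\natural(\chi(\gamma))(\chi(\mathrm{Fr})-1)^i$. Since $\bigwedge^gV$ is extremal, taking exterior products gives (b).
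\end{proof}

\section{Selmer groups of twists}\label{sec:sel}

From now on, we assume Hypothesis \ref{hyp}. Let $T=\mathrm{Hom}(T_vA,\Zp(1))$, which is the $v$-adic Tate module of the dual abelian variety $A^t$, and put $V=T[1/p]$. Let $\Sigma$ consist of the primes above $p$ and the bad primes. Let $G_\Sigma$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma$ and $\infty$. For $\fp\mid p$, let $g_\fp$ be the $\Qp$-dimension of the $v$-part of $\Lie(A/K_\fp)$. As $\Lie(A)$ is an $F$-vector space,
\begin{equation}\label{eq:g}
\textstyle\sum_{\fp\mid p}g_\fp=\frac12[K:\mathbb Q]\rank T .
\end{equation}
Similarly, both eigenspaces of a complex conjugation on $T$ have rank $\frac12\rank T$.

Let $R$ be an $\cO[G_n]$-lattice defined over a finite extension of $\Qp$, such as $\cR$, $\cM$ or the rank one module $\chi$. Put $T_R=T\otimes R$. Cohomology is computed over the finite extension and then extended to $\cO$. For $w\in\Sigma$, let $H^1_\bff(K_w,T_R)$ be the preimage of the Bloch--Kato subspace, and let $H^1_{/\bff}$ be the quotient. This quotient is zero if $w\nmid p$, and free of rank $g_\fp\rank R$ if $w=\fp$.

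Let $S(R)$ be the Selmer group of $T_R$, and let $X(R)$ be the Pontryagin dual of the Selmer group of $T_R^\vee(1)$. By Shapiro's lemma and \cite[Example 3.11]{BK90},
\[
r_n=\rank X(\cR),\qquad e_n=\len X(\cR)_\tors .
\]
Poitou--Tate duality gives an exact sequence, functorial in $R$:
\begin{multline}\label{eq:PT}
0\to S(R)\to H^1(G_\Sigma,T_R)\to\bigoplus_{\fp\mid p}H^1_{/\bff}(K_\fp,T_R)\to X(R)\\
\to H^2(G_\Sigma,T_R)\to\bigoplus_{w\in\Sigma}H^2(K_w,T_R)\to H_0(K,T_R(-1))\to0 .
\end{multline}
An abelian variety has finite torsion over any non-archimedean local field of characteristic zero. So $H^0(K_w,T_R)=0$, and the last two terms of \eqref{eq:PT} are finite. By \eqref{eq:g} and the global Euler characteristic formula, $S(\chi)$ and $X(\chi)$ have the same rank $r(\chi)$.

The complexes $R\Gamma(G_\Sigma,T\otimes\Lambda)$ and $R\Gamma(K_w,T\otimes\Lambda)$ are represented by complexes $P$ and $P_w$ of finite free $\Lambda$-modules in degrees $0,1,2$, compatibly with base change \cite[\S4.2]{Nek06}. We represent localization by chain maps $P\to P_w$.

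If $K_\fp\ne\Qp$, let $T^+\subset T$ come from the formal group of $A^t$, and put $T^-=T/T^+$. The reduction sequence of $A^t$ over the completions of $K_n$ reads
\begin{equation}\label{eq:ord}
0\to H^1(K_\fp,T^+_\cR)\to H^1_\bff(K_\fp,T_\cR)\to H^0(K_\fp,T^-_\cR\otimes\Qp/\Zp)\to0 .
\end{equation}
By the Weil bounds, $T^\pm$ and $T^\pm(-1)$ have finite coinvariants under every open subgroup. In particular, the last term of \eqref{eq:ord} is finite.

\begin{prop}\label{prop:E}
For each $\fp\mid p$, there is an admissible matrix $\cE_\fp$ such that a cocycle in $P^1_\fp\otimes\chi$ has its class in $H^1_\bff$ if and only if it is killed by $\cE_\fp(\chi)$. If $K_\fp=\Qp$, then the function
\[
\omega_\fp(\chi)=\ord\det\bigl(\exp^*_\chi H^1(K_\fp,T_\chi)\bigr)+\tfrac12g_\fp\,\ff_\fp(\chi)
\]
is constructible. Here the determinant of a lattice is taken in a fixed basis of $\Fil^0\dR(V)$.
\end{prop}

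\begin{proof}
If $K_\fp\ne\Qp$, then $H^1_\bff$ is the saturation of the image of $H^1(K_\fp,T^+_\chi)$. Apply Lemma \ref{lem:smith} to a chain map representing $T^+\to T$.

Let $K_\fp=\Qp$. Then $\exp^*_\chi$ is surjective with kernel $H^1_\bff$, since $\exp^*$ is dual to the exponential map of $A$. Choose generators $x_i$ of $\mathbf H$. As $H^2(\Qp,V\otimes\chi)=0$, their images span $H^1(\Qp,V\otimes\chi)$. The maximal minors of the matrix $(s_{x_i})$ are period functions of a single type, by Theorem \ref{thm:exp}. On each piece of a constructible partition, some square submatrix $\mathbf s$ of size $g_\fp$ is therefore invertible. By Cramer's rule, the vectors $\mathbf s^{-1}s_{x_i}$ are admissible.

Represent the $x_i$ by cocycles in $P_\fp^1$. We seek $\cE_\fp$ that kills the coboundaries and sends $x_i$ to $\mathbf s^{-1}s_{x_i}$. This linear system is solvable at each $\chi$, and hence over $\cQ$ by Lemma \ref{lem:smith}. On cocycles we then have $\exp^*_\chi=u\,\mathbf s\,\cE_\fp$. The assertion on $\omega_\fp$ follows from Theorem \ref{thm:val} and Lemma \ref{lem:smith}.
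\end{proof}

\begin{theorem}\label{thm:twist}
The function $r(\chi)$ is constant on the pieces of a finite constructible partition, and $\chi\mapsto\len X(\chi)_\tors$ is constructible. In particular, a single power of $p$ kills all the modules $X(\chi)_\tors$.
\end{theorem}

\begin{proof}
Let $H^2_c(\chi)$ be the second cohomology of the mapping fibre of $P\to\bigoplus_wP_w$, specialized at $\chi$. By Poitou--Tate duality, it is dual to $H^1(G_\Sigma,T_\chi^\vee(1))$. Hence
\[
X(\chi)=\coker\Bigl(\bigoplus_{w\in\Sigma}H^1_\bff(K_w,T_\chi)\to H^2_c(\chi)\Bigr).
\]
Now apply Proposition \ref{prop:E} and Lemma \ref{lem:smith}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Since $r_n=\sum_{\chi\in\widehat G_n}r(\chi)$, part (i) follows from Theorem \ref{thm:twist} and Lemma \ref{lem:sum}. For the other parts, we compare $\cR$ with $\cM$. For any of our functors $N$ of $R$, put
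\[
\ind N=\len\coker\bigl(N(\cR)\to N(\cM)\bigr)-\len\ker\bigl(N(\cR)\to N(\cM)\bigr).
\]
This is additive in exact sequences. Write $N_\tf=N/N_\tors$, and write $a_n\sim b_n$ if $(a_n-b_n)$ is an Iwasawa sequence.

\subsection{Torsion terms and local terms}

\begin{lemma}\label{lem:tors}
Let $k$ be $K$ or some $K_w$. Let $T'$ be a $\Zp$-lattice with a continuous action of $G_k$, whose coinvariants under every open subgroup are finite. Then $\len H_0(k,T'_\cR)$ and $\len H_0(k,T'_\cM)$ are Iwasawa sequences. The first is $O(n)$ if $k=K$.
\end{lemma}

\begin{proof}
For $\cM$, use Lemmas \ref{lem:smith} and \ref{lem:sum}. For $\cR$, let $D$ be the image of $G_k$ in $\Gamma$, and put $D_n=D\cap\Gamma^{p^n}$. Let $Y$ be the coinvariants of $T'$ under the kernel of $G_k\to D$. The length in question is $[\Gamma:D\Gamma^{p^n}]\log_p\#Y_{D_n}$.

For $n\gg0$ we have $D_{n+1}=D_n^p$. Moreover, each $\sigma\in D_n$ is then close to $1$ in the $\Zp$-algebra generated by $D$ in $\mathrm{End}(Y)$, so $\sigma^p-1$ is a unit times $p(\sigma-1)$. The augmentation ideals $I_n$ of $D_n$ thus satisfy $I_{n+1}Y=pI_nY$. Hence $\log_p\#Y_{D_n}=an+b$ for $n\gg0$, with $a=0$ if $D$ is trivial.
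\end{proof}

By duality, the lemma covers $H^2(K_w,T_R)$, $H^2(K_\fp,T_R^+)$ and the last term of \eqref{eq:ord}. It also covers $S(R)_\tors=H^0(K,T_R\otimes\Qp/\Zp)$.

\begin{lemma}\label{lem:local}
For $\fp\mid p$, we have $\ind H^1_{/\bff}(K_\fp,T_R)\sim g_\fp\len(\cM/\cR)$.
\end{lemma}

\begin{proof}
Suppose first that $K_\fp\ne\Qp$. The finite module $H^1_\bff(K_\fp,T_R)/H^1(K_\fp,T^+_R)$ has index $\sim0$. Indeed, we use \eqref{eq:ord} for $\cR$, and Lemmas \ref{lem:smith} and \ref{lem:sum} for $\cM$. The claim now follows from Lemma \ref{lem:tors} and the local Euler characteristic formula for $T\otimes\cM/\cR$ and $T^+\otimes\cM/\cR$.

Let $K_\fp=\Qp$, and let $L_n$ be a completion of $K_n$ above $\fp$. Let $A(L_n)_v$ be the $v$-adic completion of $A(L_n)$. Under the trace pairing, $\exp^*H^1(L_n,T)$ is dual to $\log A(L_n)_v$. Let $p^{u_n}$ be the generalized index of $\exp^*H^1(L_n,T)$ in the lattice spanned by our basis over the inverse different. In the notation of Appendix \ref{app},
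\[
u_n=\log_p\vol A(L_n)_v-\log_p\#A(L_n)[v^\infty].
\]
There are $\kappa_n=p^{dn}/[L_n:\Qp]$ primes above $\fp$. By Proposition \ref{prop:vol} and Lemma \ref{lem:tors}, $\kappa_nu_n\sim0$.

Consider the resolvent map $K_n\otimes_KK_\fp\to\prod_\chi C$, $y\mapsto(\sum_\sigma\chi(\sigma)\sigma y)_\chi$. By the conductor--discriminant formula, it sends the inverse different to a lattice whose determinant has valuation $\len(\cM/\cR)-\frac12\sum_\chi\ff_\fp(\chi)$. It also carries $\exp^*$ to $(\exp^*_\chi)_\chi$. Therefore
\[
\ind H^1_{/\bff}(K_\fp,T_R)=g_\fp\len(\cM/\cR)+\kappa_nu_n-\sum_{\chi\in\widehat G_n}\omega_\fp(\chi).
\]
We conclude by Proposition \ref{prop:E} and Lemma \ref{lem:sum}.
\end{proof}

The global Euler characteristic formula for $T\otimes\cM/\cR$, together with \eqref{eq:g}, gives
\[
\ind H^1(G_\Sigma,T_R)-\ind H^2(G_\Sigma,T_R)=\textstyle\sum_\fp g_\fp\len(\cM/\cR).
\]
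So \eqref{eq:PT} and the two lemmas yield $\ind X\sim\ind S\sim\ind S_\tf$. By Theorem \ref{thm:twist},
\[
\ind X_\tors=\textstyle\sum_\chi\len X(\chi)_\tors-e_n\sim-e_n .
\]
Hence $e_n\sim\ind X_\tf-\ind S_\tf$.

Let $S'$ be the functor $S$ with $A$ and $A^t$ interchanged. Then $X(R)_\tf$ is the linear dual of $S'(R^*)_\tf$. The dual of the inclusion $\cR\subset\cM$ is the inclusion $p^{dn}\cM\subset\cR$. Thus $\ind X_\tf=dn\,r_n-\ind S'_\tf$, and
\begin{equation}\label{eq:key}
e_n\sim dn\,r_n-\ind S_\tf-\ind S'_\tf .
\end{equation}

\subsection{The index of the Selmer lattice}
By Lemma \ref{lem:sum}(ii), either $r_n$ is bounded or $r_n\asymp p^{d'n}$ for some $1\le d'\le d$. In the second case, $r(\chi)$ is supported on finitely many cosets of dimension $d'$.

\begin{prop}\label{prop:S}
(i) If $r_n$ is bounded, then $\ind S_\tf-dn\,r_n$ is constant for $n\gg0$.

(ii) If $r_n\asymp p^{d'n}$ with $d'\ge1$, then $\ind S_\tf=(d-\frac{d'}2)\,n\,r_n+O(p^{d'n})$.
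\end{prop}

\begin{proof}
(i) Let $S_n$ be the Selmer group of $T$ over $K_n$. Suppose that $r_n$ is constant for $n\ge n_1$, and put $\Gamma_1=\Gal(K_\infty/K_{n_1})$. Then $\Gamma_1$ acts trivially on $S_{n,\tf}$, and $S_n^{\Gamma_1}=S_{n_1}$ by inflation--restriction. So $S_{n,\tf}/S_{n_1,\tf}$ embeds in $H^1(\Gamma_1,Y)$, where $Y=A^t(K_\infty)[v^\infty]$.

This cohomology group is cofinitely generated over $\Zp$. It is killed by the augmentation ideal of $\Gamma_1$ and by the annihilator of $Y$. The sum of these ideals contains a power of $p$, because $Y^{\Gamma_1}$ is finite. So the group is finite, and restriction $S_{n,\tf}\to S_{n+1,\tf}$ is bijective for $n\gg0$. On each $\chi$-component, restriction is multiplication by $p^d$. Thus $\ind S_\tf$ increases by $d\,r_n$ at each step.

(ii) Put $\cL=S(\cR)_\tf$, a sublattice of $\prod_\chi S(\chi)_\tf$ with quotient killed by $p^{dn}$. For $Z\subset\hG$, let $\cL_Z$ be the part of $\cL$ supported on $Z$, and let $r_Z$ be its rank. Let $i(Z)$ be its colength in $\prod_{\chi\in Z\cap\widehat G_n}S(\chi)_\tf$. Removing a subset $Z'$ from $Z$ changes $i(Z)$ by at most $dn\,r_{Z'}$.

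Let $Z=\chi_0\widehat{\Gamma'}$ be a coset of dimension $d'$. For large $n$, the ring $1_Z\cR$ is the group ring of $\Gamma'/(\Gamma')^{p^n}$. There is an exact sequence
\[
0\to P^0\otimes R\to\widetilde S(R)\to S(R)\to0,
\]
where $\widetilde S(R)\subset P^1\otimes R$ is cut out by the differential and the matrices $\cE_\fp$. Apply Proposition \ref{prop:index} to $\Gamma'$. It shows that the map $S(1_Z\cR)\to S(1_Z\cM)$ has index $\frac{d'n}2r_Z+O(p^{d'n})$.

Let $I$ be the ideal generated by the $d-d'$ elements $\gamma-\chi_0(\gamma)$, for $\gamma$ in a basis of $\ker(\Gamma\to\Gamma')$. Then $\cR[I]=p^{(d-d')n}1_Z\cR$, and $S(\cR[I])=S(\cR)[I]$ by inflation--restriction. The kernel and cokernel of $S(\cR)[I]\to\cL[I]=\cL_Z$ are subquotients of $S(\cR)_\tors^{\oplus d}$, so they have length $O(n)$. Also $\len S(1_Z\cM)_\tors=O(p^{d'n})$, by Lemma \ref{lem:smith}. Hence
\begin{equation}\label{eq:coset}
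i(Z)=(d-d')\,n\,r_Z+\tfrac{d'n}2r_Z+O(p^{d'n}).
\end{equation}

Now cover the support of $r(\chi)$ by finitely many distinct cosets $Z_j$ of dimension $d'$. Choose a product $f_j$ of elements $\gamma-\xi$ that vanishes on all the other cosets, with no factor vanishing identically on $Z_j$. Let $Z_j^\circ\subset Z_j$ be the set where $f_j\ne0$. These sets are disjoint, and $Z_j\setminus Z_j^\circ$ has $O(p^{(d'-1)n})$ elements in $\widehat G_n$.

Put $Z^\circ=\bigcup_jZ_j^\circ$. The element $\sum_jf_j$ has bounded valuation on $Z^\circ$, and it maps $\cL_{Z^\circ}$ into $\bigoplus_j\cL_{Z_j^\circ}$. So, up to $O(p^{d'n})$, the four quantities
\[
\ind S_\tf,\qquad i(Z^\circ),\qquad\textstyle\sum_ji(Z_j^\circ),\qquad\sum_ji(Z_j)
\]
agree. Since $\sum_jr_{Z_j}=r_n+O(p^{(d'-1)n})$, the result follows from \eqref{eq:coset}.
\end{proof}

\subsection{End of the proof}
Proposition \ref{prop:S} applies to both $S$ and $S'$, with the same $r_n$. If $r_n$ is bounded, then \eqref{eq:key} gives $e_n\sim-dn\,r_n\sim0$. This proves (iii), and also (ii) in this case. Otherwise, \eqref{eq:key} gives
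\[
e_n=a_n-(d-d')\,n\,r_n+O(r_n)
\]
for some Iwasawa sequence $(a_n)$. The middle term vanishes if $d'=d$, and it is an Iwasawa sequence by (i) if $d'<d$. This proves (ii).\qed

\appendix
\section{Volumes of groups of local points}\label{app}

Let $K_\fp=\Qp$. Let $L_n$ be the completions of the $K_n$ at a prime of $K_\infty$ above $\fp$, with residue fields $k_n$ of degree $f_n$. Let $\ft$ be the lattice in the $v$-part of $\Lie(A/\Qp)$ that is dual to our basis of $\Fil^0\dR(V)$. Give $\cO_{L_n}\otimes\ft$ volume $1$, and transport the measure to $A(L_n)_v$ by the logarithm near the origin.

\begin{prop}\label{prop:vol}
For $n\gg0$, the number $\log_p\vol A(L_n)_v$ is a linear combination of $[L_n:\Qp]$, $f_n$, $n$ and $1$, with periodic rational coefficients. It is constant if $\fp$ splits completely in $K_\infty$.
\end{prop}

\begin{proof}
The last assertion is clear. Below, all orders, indices and volumes refer to $v$-parts. We call a sequence \emph{good} if its logarithm has the stated form. If $\mathbf G$ is a commutative algebraic group over some $k_{n_1}$ with an action of $\cO_F$, then $\#\mathbf G(k_n)$ is good. Indeed, the theorems of Chevalley and Lang reduce this to finite, connected unipotent and semi-abelian groups. The last case follows from the proof of Lemma \ref{lem:tors}.

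Choose a finite Galois extension $L'/\Qp$ over which $A$ has split semistable reduction. Put $L'_n=L'L_n$, with integers $\cO_n$ and maximal ideal $\fm_n$. For $n\gg0$, the group $\Delta=\Gal(L_n'/L_n)$ is independent of $n$. The different of $L_n'/L_n$ contains $\fm_n^\delta$ for a fixed $\delta$, by \cite[\S3.2]{Tat67}.

Given $c$, there is an $N$ with the following property. For $n\ge n_1\gg0$ with $n\equiv n_1\bmod N$, there is a $\Delta$-equivariant isomorphism of $\cO_{L'}$-algebras
\begin{equation}\label{eq:trunc}
\cO_n/\fm_n^c\cong(\cO_{n_1}/\fm_{n_1}^c)\otimes_{W(k_{n_1})}W(k_n).
\end{equation}
This is clear if the tower is unramified. Otherwise the fields $L_n'\Qp^{\rm ur}$ are, for $n\gg0$, successive layers of a cyclotomic $\Zp$-extension. Modulo the $c$-th powers of the maximal ideals, the norm between two high layers is a $\cG$-equivariant ring isomorphism \cite[\S2.2]{Win83}. It induces the $p^{n-n_1}$-th power map on the residue field. Taking invariants under $G_{L_n'}$ gives \eqref{eq:trunc}. We now fix the class of $n$ modulo $N$.

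Raynaud's uniformization \cite{BL91} gives $A(L'_n)=B(L_n')/Y$, compatibly with $\Delta$ and $\cO_F$. Here $B$ is a semi-abelian scheme over $\cO_{L'}$ and $Y\subset B(L')$ is a lattice. Let $X_*$ be the cocharacter group of the toric part of $B$. The valuation map $\val_n:B(L'_n)\to X_*$ has kernel $B(\cO_n)$, and it embeds $Y$ with finite index. Put
\[
U^i=\ker\bigl(B(\cO_n)\to B(\cO_n/\fm_n^i)\bigr),\qquad\ft^i=\Lie(B)\otimes\fm_n^i .
\]
Then $U^i/U^j\cong\ft^i/\ft^j$ for $i\le j\le2i$.

The fractional ideal $\fm_n^{-\delta}$ contains an element of trace $1$. Let $i>\delta$. Averaging against this element, we can modify a cocycle in $U^{i+\delta}$ by a coboundary from $U^i$ so that it takes values in $U^{2i}$. By iteration, $H^1(\Delta,U^{i+\delta})\to H^1(\Delta,U^i)$ is zero. We deduce the following, and its analogue for the $\ft^i$.
\begin{itemize}
\item[$(*)$] For $i>\delta$, a class modulo $U^i$ contains a $\Delta$-invariant point if and only if it contains a point that is invariant modulo $U^{i+\delta}$.
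\end{itemize}
Put $j=\delta+1$. The volume of $A(L_n)_v$ is the product of the four quantities
\begin{gather*}
\vol\bigl((U^j)^\Delta\bigr),\qquad[B(\cO_n)^\Delta:(U^j)^\Delta],\qquad[\val_n(B(L'_n)^\Delta):\val_n(Y^\Delta)],\\
\#\ker\bigl(H^1(\Delta,Y)\to H^1(\Delta,B(L_n'))\bigr).
\end{gather*}
We show that each is good.

By $(*)$, the filtrations $(U^i)^\Delta$ and $(\ft^i)^\Delta$ have the same graded pieces for $i\ge j$. So the first quantity is the volume of $\cL=(\ft^j)^\Delta$. In terms of generalized indices,
\[
\vol(\cL)^{-\#\Delta}=[\cO_n\otimes\ft:\ft^0]\,[\ft^0:\cO_n\cL].
\]
The logarithm of the first factor is a constant times $[L_n:\Qp]$. Using a basis of $\cO_n$ and its trace dual, we see that $\cO_n\cL\supset\ft^{j+\delta}$. By $(*)$ and \eqref{eq:trunc}, the module $\ft^0/\cO_n\cL$ is then obtained from a fixed one by unramified base change. So the logarithm of its order is a constant times $f_n$.

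By $(*)$, the second quantity is the order of the image of $B(\cO_n/\fm_n^{j+\delta})^\Delta$ in $B(\cO_n/\fm_n^j)$. By \eqref{eq:trunc} and the Greenberg functor, the source and the kernel of this map are the groups of $k_n$-points of fixed algebraic groups. So this quantity is good.

The $\Delta$-module $B(L'_n)/U^{j+\delta}$ is the pushout of $X_*\otimes(L_n'^\times/(1+\fm_n^{j+\delta}))$ and $B(\cO_n/\fm_n^{j+\delta})$ over $X_*\otimes(\cO_n/\fm_n^{j+\delta})^\times$. It therefore depends functorially on the ring $\cO_n/\fm_n^{j+\delta+1}$. By $(*)$ and \eqref{eq:trunc}, the subgroups $\val_n(B(L_n')^\Delta)$ of $X_*$ increase with $n$, so they stabilize. On $Y$, the map $\val_n$ is a fixed map multiplied by the ramification index of $L'_n/L'$. Hence the third quantity is $p^{an+b}$ for $n\gg0$.

The fourth quantity is non-decreasing and bounded, so it is eventually constant.
\end{proof}

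\end{document}
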